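\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Inn}{{\rm Inn}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\supp}{{\rm supp}\,}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fz}{{\mathfrak z}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1:}}

\title{Infinitely divisible measures on discrete groups\\ and on arbitrary Lie groups}
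\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A probability measure on a group is infinitely divisible if it has convolution roots of all orders, and embeddable if it lies on a continuous convolution semigroup. We study infinitely divisible measures on Lie groups with any number of components. Each one is a translate of an embeddable measure on a group $H\rtimes\R$, where $H$ is the closed subgroup generated by its support. On a discrete group it is a translate of a Poisson measure, and all infinitely divisible measures are embeddable if and only if the identity is the only element with roots of all orders. On any Lie group, the only obstruction to embeddability is escape of the roots in the group of components. The proofs rest on a shifted convolution property for roots and on a rigidity property of shears acting on measures, which uses the divergence of $\sum 1/p$. The description fails on a point-wise distal totally disconnected group.
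\end{abstract}

\section{Introduction}

Let $G$ be a locally compact group with identity $e$ and identity component $G^0$. Let $P(G)$ be the convolution semigroup of Radon probability measures on $G$, with the weak topology. We identify points with Dirac measures. We write $\omega_C$ for the Haar probability measure of a compact subgroup $C$, and $G(\mu)$ for the closed subgroup generated by the support of $\mu$.

A measure $\mu\in P(G)$ is {\it infinitely divisible} if it has an $N$-th root in $P(G)$ for every $N$. It is {\it embeddable} if $\mu=\gamma_1$ for a {\it continuous convolution semigroup}, that is, a continuous homomorphism $t\mapsto\gamma_t$ from $[0,\infty)$ to $P(G)$. Here $\gamma_0$ may be any $\omega_C$. The group has the {\it embedding property} if all its infinitely divisible measures are embeddable. In this paper a Lie group may have any number of components, so discrete groups are included. The embeddable measures on a discrete group are its (compound) Poisson measures.

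The embedding problem goes back to Parthasarathy \cite{Pa}; see \cite{Si} and \cite{He} for the early results. The point mass at $1$ on the discrete group $\Q$ shows that in general a translation must be allowed. Dani and McCrudden \cite{DM2,DM3} proved the embedding property for connected Lie groups having a linear representation with discrete kernel. Dani, Guivarc'h and Shah \cite{DGS} treated certain groups with a central torus, and they record the conjecture that all connected Lie groups have the property. For discrete groups, special classes were treated by Martin-L\"of \cite{ML}, finitely generated groups of matrices with algebraic entries by Dani and Shah \cite{DS}, and linear groups, up to translation, by Barnes and McCrudden \cite{BM}. These results depend on compactness of the sets of roots or on linear representations, and neither is available on a general group.

Our starting point is the work of Raja and Shah \cite{RS}. They characterised point-wise distal groups by the shifted convolution property (SCP), which asks that convolution powers that do not dissipate converge to a Haar measure when shifted by the powers of one normalising element. They also compared actions on a connected Lie group with the induced actions on measures, and found that shears into a central torus separate the two. Both themes turn out to govern convolution roots. We prove the following.

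\begin{enumerate}
\item[(i)] Let $\mu$ be infinitely divisible on a Lie group $G$, and let $H=G(\mu)$. Then there are a one-parameter group $\alpha$ of automorphisms of $H$, a continuous convolution semigroup $(\gamma_t)$ on $H\rtimes_\alpha\R$ and an element $z$ commuting with it, such that $\mu=\gamma_1z$ (Theorem \ref{main}).
\item[(ii)] A discrete group has the embedding property if and only if $e$ is its only element with roots of all orders (Theorem \ref{discrete}).
\item[(iii)] A measure on a Lie group $G$ is embeddable in $G$ itself if and only if it has roots of all orders whose images on $G/G^0$ form a tight family (Theorem \ref{crit}).
\end{enumerate}

By (iii), every Lie group with finitely many components has the embedding property, which covers the conjecture above. In (i), neither the automorphisms $\alpha_t$ nor the assumption that $G$ is a Lie group can be dropped.

We first show that the powers $\lambda^k$, $k\le N$, of high roots $\lambda$ become tight when shifted by the powers of one element $x$. Conjugation by $x^k$ is then bounded on $H$, except for shears into a torus. When $H$ is disconnected this torus need not be central in $H$. We control the shears by integer relations between roots of unity, and this is where the primes enter. The use of the linear span of $\Ad(H)$ and the idea of conjugating roots come from \cite{DM1,DM3}. Fourier analysis along a central torus was brought to the problem in \cite{DGS}.

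Section 2 contains preliminaries, and Section 3 the shifted convolution property for roots. In Section 4 we pass to the limit and settle the case of discrete groups. Section 5 deals with shears. The results for general Lie groups are proved in Section 6, and Section 7 gives two examples.

\section{Preliminaries}

We call a set {\it bounded} if it is relatively compact; for probability measures this means tight. If $\theta$ and $\theta\theta'$ range over bounded sets of measures, so does $\theta'$. For a second countable Lie group $H$, we give $\Aut(H)$ the topology of locally uniform convergence of automorphisms and their inverses. By Ascoli's theorem, a set of automorphisms $\alpha$ is bounded exactly when the derivatives $d\alpha^{\pm1}$ at $e$ are bounded and $\alpha^{\pm1}(g)$ is bounded for each $g\in H$. We write $T(H)$ for the maximal torus of the centre of $H^0$. A normal torus in a connected group is central, so $T(H/T(H))$ is trivial.

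A linear group is {\it almost algebraic} if it is open in a real algebraic group. An algebraic homomorphism of such a group has closed image. Hence a set that is bounded modulo each of two normal almost algebraic subgroups is bounded modulo their intersection.

Let $\mu$ be infinitely divisible on a Lie group $G$ and put $H=G(\mu)$, which is second countable. A {\it root sequence} consists of measures $\lambda_n$ with $\lambda_n^{N_n}=\mu$, where each positive integer divides $N_n$ for all large $n$. We usually suppress $n$. Unless a range is specified, a quantity depending on $k$ is called bounded if it is bounded uniformly in $n$ and $0\le k\le N$. We pass to subsequences freely. To {\it pass to a power} is to replace $(\lambda,N)$ by $(\lambda^r,N/r)$, where $r$ is fixed unless stated otherwise.

The first lemma is standard (cf.\ \cite{DM1}).

\begin{lemma}\label{roots}
The measure $\lambda$ is carried by a coset $Hx_1$, where $x_1$ normalises $H$ and $x_1^N\in H$. There are $x_k\in Hx_1^k$, with $x_0=e$ and $x_{k+N}=x_k$, such that $\lambda^kx_k^{-1}$, $x_k\mu x_k^{-1}$ and $x_k^{-1}\mu x_k$ are bounded.
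\end{lemma}

\begin{proof}
Let $g,g'\in\supp\lambda$ and $g''\in\supp\lambda^{N-1}$. Then $gg''$ and $g'g''$ lie in $H$. Hence so do $g'g^{-1}$ and $g(g''g')g^{-1}$. The products $g''g'$ are dense in $\supp\mu$, so $gHg^{-1}\subset H$. Symmetrically $g^{-1}Hg\subset H$, and clearly $g^N\in H$.

Let $E$ be compact with $\mu(E)>1-\varepsilon$. Since $\mu=\lambda^k\lambda^{N-k}=\lambda^{N-k}\lambda^k$, some right translate and some left translate of $E$ have $\lambda^k$-measure greater than $1-\varepsilon$. Fix such a set $E_0$ for $\varepsilon=1/2$, and for $0<k<N$ choose $x_k\in\supp\lambda^k$ in both of its translates. For $\varepsilon\le1/2$ the translates of $E$ meet those of $E_0$. Thus $\lambda^k(EE^{-1}E_0E_0^{-1}x_k)>1-\varepsilon$. So $\lambda^kx_k^{-1}$ is bounded, and likewise $x_k^{-1}\lambda^k$. Finally use $(\lambda^kx_k^{-1})(x_k\mu x_k^{-1})=\mu(\lambda^kx_k^{-1})$ and its mirror image.
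\end{proof}

For connected groups, results of the following kind are in \cite{DR}.

\begin{lemma}\label{aut}
A set of automorphisms $\alpha$ of $H=G(\mu)$ for which the measures $\alpha^{\pm1}(\mu)$ are bounded has bounded image in $\Aut(H/T(H))$.
\end{lemma}

\begin{proof}
We may assume that the set is symmetric and that $T(H)$ is trivial. Replace $\mu$ by $\sum_{j\ge1}2^{-j}((\mu+\check\mu)/2)^j$, where $\check\mu$ is the reflection of $\mu$. Then $\mu$ has full support. Hence, in a finite-dimensional space of continuous functions on $H^0$, a family that is bounded in $\mu$-probability is bounded.

The matrix entries of $\Ad\circ\alpha=d\alpha\,\Ad(\cdot)\,d\alpha^{-1}$ lie in the span of those of $\Ad$, so they are bounded in this span. Differentiating at $e$, we see that the action of $d\alpha$ on the quotient of the Lie algebra by its centre is bounded.

Since $H^0$ has no central torus, $\Aut(H^0)$ is almost algebraic \cite{Da}. So on $H^0$ we can write $\alpha=\beta\alpha'$, with $\beta$ bounded and $\alpha'$ trivial modulo the centre. Then $\alpha'(g)=\varphi(g)g$, where $\varphi$ is a homomorphism into the identity component of the centre, which is a vector group. These $\varphi$ are bounded in probability, hence bounded. Thus $\alpha$ is bounded on $H^0$.

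Finally let $g\in H$ and let $E$ be a compact neighbourhood of $e$ in $H^0$. As $\mu(gE)>0$, all the sets $\alpha(g)\alpha(E)$ meet one compact set. So $\alpha(g)$ is bounded.
\end{proof}

It follows that the conjugations by the $x_k$ are bounded in $\Aut(H/T(H))$, and that they carry each bounded subset of $H$ into a single bounded set. From $\lambda^{j+k}=\lambda^j\lambda^k$ we then get that
\begin{equation}\label{quasi}
x_{j+k}x_k^{-1}x_j^{-1}\ \hbox{ is bounded in } H\quad(0\le j,k\le N).
\end{equation}

\begin{lemma}\label{lin}
In a fixed finite-dimensional real vector space, let $\sigma=\sigma_n$ be operators and $a_k=a_{n,k}$ vectors. Suppose that $\sigma^k$ and $a_{j+k}-a_j-\sigma^ja_k$ are bounded for $0\le j,k\le N$. Put $b=N^{-1}\sum_{0\le i<N}a_i$ and $v=(1-\sigma)b+a_N/N$. Then for $k\le N$,
$$a_k=(1-\sigma^k)b+\frac1N\sum_{0\le i<k}\sigma^ia_N+O(1)=\sum_{0\le i<k}\sigma^iv+O(1).$$
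\end{lemma}

\begin{proof}
Average $a_k=a_{k+i}-\sigma^ka_i+O(1)$ over $0\le i<N$, and use $a_{i+N}-a_i=\sigma^ia_N+O(1)$.
\end{proof}

\section{Shifted convolution powers of roots}

\begin{theorem}\label{shift}
Let $(\lambda_n,N_n)$ be a root sequence on a Lie group. After passing to a power, there are elements $x\in Hx_1$, one for each $n$, such that $\lambda^kx^{-k}$ is bounded.
\end{theorem}

\begin{proof}
We must make $x^kx_k^{-1}$ bounded. We do so modulo a decreasing chain of characteristic subgroups of $H$. By (\ref{quasi}), boundedness for $k\le\varepsilon N$, with $\varepsilon>0$ fixed, implies boundedness for $k\le2N$. We may factor out the compact group $T(H)$.

\step1 We work modulo $H^0$, so $\lambda$ is a measure on a discrete group. In $\ell^2$ we have
$$\|\lambda^k\|^2-\|\lambda^{k+1}\|^2=\int\|g\lambda^k-\lambda^{k+1}\|^2\,d\lambda(g).$$
So some $x\in\supp\lambda$ satisfies $\sum_{k<N}\|x\lambda^k-\lambda^{k+1}\|^2\le1$.

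Let $q_1(k)\ge q_2(k)\ge\cdots$ be the masses of the atoms of $\lambda^k$, and let $q$ be the largest mass of an atom of $\mu$. Each sum $q_1(k)+\dots+q_i(k)$ is non-increasing in $k$. Fix an integer $r>2/q$ and put $\delta=q/8r$. Then $q_1(k)\ge q$ and $q_r(k)<q/2$. By monotonicity, $[0,N]$ contains an interval, of length a fixed proportion of $N$, on which each of $q_1,\dots,q_r$ varies by at most $\delta$. At its first point $q_i-q_{i+1}\ge4\delta$ for some $i<r$. Let $u$ be the midpoint of this gap.

Throughout the interval, all values of $\lambda^k$ are at distance at least $\delta$ from $u$, and $E_k=\{\lambda^k>u\}$ is non-empty. Therefore $xE_k=E_{k+1}$ with at most $\delta^{-2}$ exceptions. So there are a fixed $\varepsilon>0$ and an index $a$ such that $x^kE_a=E_{a+k}$ for $k\le\varepsilon N$. Since $u\ge2\delta$, the sets $E_kx_k^{-1}$ lie in one finite set. Thus $x^kfx_a=f'x_{a+k}$ with $f,f'$ in that set, and
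$$x^kx_k^{-1}=f'\,(x_{k+a}x_a^{-1}x_k^{-1})\,(x_kf^{-1}x_k^{-1})$$
is bounded.

\step2 We now work modulo the radical $R$ of $H^0$. After altering the $x_k$ by bounded factors, we have $x_k=a_kx^k$ with $a_k\in S=H^0/R$. The outer automorphism group of $S$ is finite. Passing to a power and multiplying $x$ by an element of $S$, we may assume that $x$ centralises $S$. Then $\Ad(a_k)$ is bounded, so after another bounded alteration $a_k$ is central in $S$.

The centre of $S$ lies in a closed connected abelian subgroup $A$ (\cite{Ho}, Chapter XVI). By (\ref{quasi}), Lemma \ref{lin} applies with $\sigma=1$ in the quotient of $A$ by its maximal torus. It gives $v\in A$ such that $(vx)^kx_k^{-1}$ is bounded. We replace $x$ by $vx$.

\step3 We descend the closed derived series of $R$. At each stage we may assume that $x_k=a_kx^k$, where $a_k$ lies in a connected abelian layer $A$ of the series. The element $x^k$ acts on $A$ as $x_k$ does, hence boundedly. We apply Lemma \ref{lin} modulo the maximal torus of $A$, with $\sigma$ the action of $x$, and again replace $x$ by $vx$.
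\end{proof}

Put $\rho=\lambda x^{-1}$, $\sigma=\Inn(x)|_H$ and $h=x^N$. For integers $a\le b$ put
$$\nu^{(n)}_{a,b}=\sigma^a(\rho)\,\sigma^{a+1}(\rho)\cdots\sigma^{b-1}(\rho).$$
Then
\begin{equation}\label{twist}
\sigma^N=\Inn(h),\quad\sigma(h)=h,\quad\mu=\nu^{(n)}_{0,N}h,\quad\nu^{(n)}_{0,k}\hbox{ is bounded}.
\end{equation}
For a measure $\mu$ on any second countable Lie group $H$, we call a sequence $(\rho_n,\sigma_n,h_n,N_n)$ satisfying (\ref{twist}), with $N_n$ as before, a {\it twisted root sequence}. Then $h$ is bounded, and $\nu^{(n)}_{a,b}$ is bounded as long as $a/N$ and $b/N$ are. We write $\Gamma=H/H^0$. Given a torus $T$ normal in $H$, we consider the following condition.

\begin{enumerate}
\item[(R)] $\sigma$ fixes $T$ pointwise, $\sigma^k$ is bounded in $\Aut(H/T)$, and each element of $\Gamma$ is fixed by $\sigma_n$ for all large $n$.
\end{enumerate}

\begin{lemma}\label{normal}
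After passing to a power, with exponent depending on $n$, the twisted root sequence obtained from Theorem \ref{shift} satisfies {\rm(R)} for $T=T(H)$, and $\sigma$ acts trivially on $\pi_1(H^0)$ modulo torsion.
\end{lemma}

\begin{proof}
We already know that $\sigma^k$ is bounded modulo $T$. We may assume that all $h_n$ lie in one component of $H$. On either of the lattices $\pi_1(T)$ and $\pi_1(H^0)/{\rm torsion}$, the automorphisms $\sigma_n^{N_n}$ then act by one fixed matrix. This matrix has roots of all orders in the residually finite group $GL_d(\Z)$, so it is the identity. The torsion of $GL_d(\Z)$ has bounded order, so a fixed power of $\sigma$ acts trivially on both lattices.

For $g\in\Gamma$, the elements $\sigma^k(g)$, $k\le N$, lie in a finite set independent of $n$. So the period of $g$ under $\sigma_n$ is bounded for large $n$. Pass to the power $r_n=j_n!$, where $j_n\to\infty$ so slowly that $r_n^2$ divides $N_n$.
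\end{proof}

\section{Limits of roots and discrete groups}

Fix a free ultrafilter on the indices $n$. Limits in $n$ are taken along it, unless stated otherwise. Let $\Lambda$ be the ordered group of integer sequences $k=(k_n)$ with $k_n/N_n$ bounded, modulo the ultrafilter. Put $\tau(k)=\lim k_n/N_n$, and call $k$ {\it small} if $\tau(k)=0$. For rational $s$ we have $sN\in\Lambda$. Given a twisted root sequence, put $\nu_{a,b}=\lim\nu^{(n)}_{a_n,b_n}$ for $a\le b$ in $\Lambda$. A diagonal argument gives the following principle.

\begin{enumerate}
\item[(D)] Let $f_n$ be maps from the integers to a metric space, and write $f(k)=\lim f_n(k_n)$. If $\tau(k^{(i)})\to t$ and $f(k^{(i)})\to y$ as $i\to\infty$, then some $k\in\Lambda$ has $\tau(k)=t$ and $f(k)=y$. If all $k^{(i)}\ge0$, we can take $k\ge0$.
\end{enumerate}

Suppose now that $\sigma^k$ is bounded in $\Aut(H)$. By (D),
$$B=\{(\lim\sigma^k,\tau(k)):k\in\Lambda\}$$
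is a closed abelian subgroup of $\Aut(H)\times\R$. Its projection to $\R$ is proper and surjective. So $B$ is locally compact, and it contains one-parameter subgroups of the form $(\alpha_t,t)$. For $k\ge0$ in $\Lambda$ put
$$\theta_k=\nu_{0,k}\cdot(\lim\sigma^k,\tau(k))\in P(H\rtimes B),\qquad\Sigma_t=\{\theta_k:\tau(k)=t\}.$$
Then $\theta_j\theta_k=\theta_{j+k}$, and $\bigcup_{s\le t}\Sigma_s$ is compact by (D). With $h_\infty=\lim h_n$, the element $z_0=(\Inn(h_\infty),1)^{-1}h_\infty$ is central in $H\rtimes B$, and $\mu=\theta_Nz_0$.

The next result adapts the classical construction for compact sets of roots (\cite{Si}; \cite{He}, Chapter III).

\begin{proposition}\label{limit}
Suppose that $\sigma^k$ is bounded in $\Aut(H)$.
\begin{enumerate}
\item[(1)] The minimal ideal $M$ of $\Sigma_0$ is a compact group whose identity is $\omega_C$, for a compact subgroup $C$ of $H$. Its elements have the form $\omega_Cg$ with $g$ normalising $C$. There is a small $m\ge0$ such that $\theta_k\in M$ for all small $k\ge m$. Each element of $\Sigma_0$ is carried by one coset $Cg$ with $\omega_Cg\in M$. Each $\Sigma_t$ with $t>0$ is a single $M$-orbit.
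\item[(2)] For every one-parameter subgroup $(\alpha_t,t)$ of $B$, there is a continuous convolution semigroup $\gamma_t\in\Sigma_t$ on $H\rtimes_\alpha\R\subset H\rtimes B$, with $\gamma_0=\omega_C$, such that $\mu=\gamma_1z$ for some $z\in H\rtimes_\alpha\R$ commuting with all $\gamma_t$.
\item[(3)] If $B$ is a Lie group, then after passing to a power we can choose $\alpha$ and $\gamma$ so that $z=z_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The minimal ideal of a compact abelian semigroup is a group. A group of probability measures consists of translates of a Haar measure by normalising elements (\cite{He}, \S1.2). Here $C\subset H$, because each $\theta_k$ is carried by a coset of $H$. Choose $m$ with $\theta_m=\omega_C$. Then $\theta_k=\omega_C\theta_{k-m}$ for $k\ge m$, and $\omega_C\Sigma_0=M$. If $j\le k$ and $\tau(j)=\tau(k)>0$, then $\theta_k=\theta_j(\omega_C\theta_{k-j})$. This proves (1).

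(2) Let $\Sigma'_t$ be the set of $C$-invariant elements of $\Sigma_t$ carried by $H\cdot(\alpha_t,t)$. Then $M'=\Sigma_0'$ is a compact abelian Lie group, and each $\Sigma'_t$ is a single $M'$-orbit. As $t\to0$, the sets $\Sigma_t'$ accumulate only on $M'$.

For small $\varepsilon$ there is a continuous $M'$-equivariant retraction of $\bigcup_{t\le\varepsilon}\Sigma'_t$ onto $M'$. Indeed, extend a faithful representation of $M'$ to a continuous matrix-valued function, average to make it equivariant, and project from an invariant tubular neighbourhood of $M'$. Let $\beta_t$ be the unique point of $\Sigma'_t$ that retracts to $\omega_C$. It is continuous in $t$, by compactness.

For small $s,t$ we have $\beta_s\beta_t=\exp(\varphi(s,t))\beta_{s+t}$. Here $\varphi$ is continuous with values in the Lie algebra of $M'$, $\varphi(0,t)=0$, and
$$\varphi(s,t)+\varphi(s+t,u)=\varphi(t,u)+\varphi(s,t+u).$$
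Fix a small $\delta>0$ and put
$$b(t)=\frac1\delta\int_0^t\varphi(u,\delta)\,du-\frac1\delta\int_0^\delta\varphi(t,u)\,du.$$
Average the identity over $u\in[0,\delta]$, and use its special case $\varphi(s,u+\delta)-\varphi(s,u)=\varphi(s+u,\delta)-\varphi(u,\delta)$. This gives $\varphi(s,t)=b(s+t)-b(s)-b(t)$. So $\gamma_t=\exp(b(t))\beta_t$ is a local semigroup, and it extends to all $t\ge0$.

By (1), $\theta_N=\gamma_1g$ with $\omega_Cg\in M$. The element $z=gz_0$ commutes with all $\gamma_t$, and $\mu=\gamma_1z$. This equation forces $z\in H\rtimes_\alpha\R$.

(3) Now $M$ is a Lie group. Passing to the $r$-th power replaces $M$ by its subgroup of $r$-th powers, so we may assume that $M$ is a torus. Multiply $\gamma_t$ by a one-parameter subgroup of $M$ that reaches $\omega_Cg$ at time $1$.
\end{proof}

\begin{lemma}\label{comp}
Suppose that each element of $\Gamma$ is fixed by $\sigma_n$ for all large $n$. After passing to a power, there are a finite subgroup $F$ of $\Gamma$, a constant $c$, and a Poisson semigroup $(p_t)$ on $\Gamma$ with $p_0=\omega_F$ and $p_t(F)\ge1-ct$, such that the following holds. The image of $\nu_{a,b}$ on $\Gamma$ is $p_{\tau(b-a)}$ if $\tau(b-a)>0$. It is carried by $F$ if $b-a$ is small, and it equals $\omega_F$ if moreover $b-a$ exceeds a certain small index.
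\end{lemma}

\begin{proof}
Apply Proposition \ref{limit} to $\Gamma$. Here every $\lim\sigma^k$ is the identity, so $B=\R$ and $M$ is finite. Passing to a power makes $M$ trivial. Then $\Sigma_t=\{\gamma_t\}$ for $t>0$. Finally, a continuous convolution semigroup on a discrete group is norm continuous, so it has a bounded generator.
\end{proof}

\begin{theorem}\label{discrete}
Let $G$ be a discrete group. Every infinitely divisible $\mu\in P(G)$ has the form $p\,h$, where $p$ is a Poisson measure on $G(\mu)$ and $h$ is a central element of $G(\mu)$ that has roots of all orders in $G$. The group $G$ has the embedding property if and only if $e$ is its only element with roots of all orders.
\end{theorem}

\begin{proof}
We use Theorem \ref{shift} and Lemmas \ref{normal} and \ref{comp}. The elements $h_n=x^{N_n}$ are bounded, so we may assume that they all equal one element $h$. Then $h$ has roots of all orders, and $\mu=p_1h$. Each element of $G(\mu)$ is fixed by $\sigma_n^{N_n}=\Inn(h)$ for large $n$, so $h$ is central.

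This also proves that the stated condition is sufficient. It is necessary because a Poisson measure gives positive mass to $e$, so no Dirac measure other than $\delta_e$ is embeddable.
\end{proof}

In particular, all residually finite groups have the embedding property.

\section{Actions of shears on spaces of measures}

In this section $H$ is a second countable Lie group, and $T$ is a normal torus with Lie algebra $\ft$. A bar denotes reduction modulo $T$. We are given a twisted root sequence of $\mu\in P(H)$ that satisfies (R).

A {\it cocycle} is a continuous map $w:H\to\ft$ with $w(gg')=w(g)+\Ad(g)w(g')$. It vanishes on $T$, so it is a function on $\bar H$. Its restriction $\dot w$ to $H^0$ is a homomorphism, which we identify with its derivative. If $\dot w=0$, then $w$ is a function on $\Gamma$. The {\it shear} $S_w(g)=\exp(w(g))\,g$ is an automorphism of $H$. We have $S_wS_{w'}=S_{w+w'}$ and
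\begin{equation}\label{conj}
S_w\sigma^kS_w^{-1}=\sigma^kS_{w\circ\sigma^k-w}.
\end{equation}
We call a sequence $w=w_n$ {\it correcting} if the automorphisms (\ref{conj}) are bounded. By (R), this holds exactly when their derivatives $d\sigma^k+\dot w\circ\sigma^k-\dot w$ are bounded. So the property is unaffected by adding cocycles whose restrictions to $H^0$ are bounded, or are fixed by $\sigma$.

Let $\cW$ be either the space of all cocycles, or a finite-dimensional subspace that contains the coboundaries and is invariant under all $\sigma_n$. Put $W=\{\dot w:w\in\cW\}$. This space is finite-dimensional, and $\sigma$ acts on it by composition. We have $\sigma^N=1$ on $W$, because $h$ centralises $T$. The limits $\lim\sigma^k|_W$, $k\in\Lambda$, form a compact abelian Lie group $K$.

We pass to a power so that $K$ is a torus and Lemma \ref{comp} holds. From now on $B,C,m,\theta_k$ refer to Proposition \ref{limit} applied to $\bar H$. The group $C$ maps onto $F$. Let $H_1$ be the inverse image of $F$ in $H$.

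We identify a character $\chi$ of $T$ with a linear form on $\ft$ when convenient, and we put $\chi^g(t)=\chi(gtg^{-1})$. Fix a Borel section $s:\bar H\to H$, and write $g=t\,s(\bar g)$. For $\theta\in P(H)$, let $\hat\theta_\chi\in L^\infty(\bar\theta)$ be the conditional expectation of $\chi(t)$ given $\bar g$. These functions and $\bar\theta$ determine $\theta$, and $S_w$ multiplies $\hat\theta_\chi$ by $e^{i\chi(w)}$. By Lusin's theorem, on the set of measures with a given image $\bar\theta$, the map $\theta\mapsto\hat\theta_\chi$ is continuous for the weak topology of $L^2(\bar\theta)$.

Let $g,g'$ have law $\theta$, have the same image in $\bar H$, and be conditionally independent given this image. We measure the spread of $\theta$ along the fibres by the number $J_\chi(\theta)\ge0$ defined by
\begin{equation}\label{J}
J_\chi(\theta)^2=\frac1{|F|}\sum_{f\in F}\E|1-\chi^f(g'g^{-1})|^2=2-\frac2{|F|}\sum_{f\in F}\int|\hat\theta_{\chi^f}|^2\,d\bar\theta.
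\end{equation}
It is unchanged by automorphisms fixing $T$ pointwise, by right translations, and by left translations by elements of $H_1$. If $\theta$ is carried by $H_1$, using $g^{-1}g'$ in (\ref{J}) gives the same number.

We begin with an arithmetic lemma.

\begin{lemma}\label{arith}
Let $e_0,\dots,e_d$ be characters of $\Q/\Z$, and let $J:\Q/\Z\to[0,\infty)$. Suppose that $J(s_0)\le\sum_{i=1}^r|c_i|J(s_i)$ whenever $c_i\in\Z$ and $e_j(s_0)=\sum_{i=1}^rc_ie_j(s_i)$ for all $j$. If $J$ is square summable over the rational points of some non-empty open arc, then $J=0$.
\end{lemma}

\begin{proof}
Let $\ell$ be the length of the arc. Choose $Q$ with $(d+1)\phi(Q)/Q<\ell$, where $\phi$ is Euler's function. The numbers $e_j(1/Q)$ are roots of one monic integer polynomial of degree $D\le(d+1)\phi(Q)$. Dividing $X^i$ by this polynomial, we find a constant $A$ such that
$$J(s+i/Q)\le A\sum_{0\le l<D}J(s+l/Q)\qquad(s\in\Q/\Z,\ 0\le i<Q).$$
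Let $s$ range over an arc of length $1/Q$ chosen so that all the points on the right lie in the given arc. It follows that $J$ is square summable on $\Q/\Z$.

Classify the primes $p$ according to the set $\{j:e_j(1/p)=1\}$. Over one of the classes, $\sum1/p$ diverges. For distinct $p,p'$ in that class,
$$(1-e_j(1/p'))\sum_{0\le i<p}e_j(i/p)=0\qquad\hbox{for all }j.$$
Hence
$$J(s)\le\sum_{0<i<p}J(s+i/p)+\sum_{0\le i<p}J(s+i/p+1/p').$$
The second sum tends to $0$ as $p'\to\infty$. By the Cauchy--Schwarz inequality, $\sum_{0<i<p}J(s+i/p)^2\ge J(s)^2/p$. These sums involve disjoint sets of points for different $p$. Summing over the class gives $J(s)=0$.
\end{proof}

A limit of shears of $\mu$ can be more spread out than $\mu$, as in Example 7.2 of \cite{RS}. The next lemma shows that this does not happen at small indices.

\begin{lemma}\label{noloss}
Suppose that $\cW$ contains a correcting sequence. Then for each small $j\ge0$ there are $g,g'\in H_1$ with $\lim\sigma^j(\mu)=g^{-1}\mu g'$.
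\end{lemma}

\begin{proof}
Let $w$ be correcting, and put $y_a=w-w\circ\sigma^a$. By (\ref{conj}),
\begin{equation}\label{split}
\sigma^a=(S_w\sigma^aS_w^{-1})\,S_{y_a}.
\end{equation}
For $a\in\Lambda$, the first factor converges to an automorphism fixing $T$ pointwise. Put $k=j+m$, and for $s\in\Q$ put $J_\chi(s)=J_\chi(\nu_{sN-k,sN+k})$. This function has period $1$. By (\ref{split}),
$$J_\chi(s)=J_\chi\bigl(\lim S_{y_{sN}}(\nu^{(n)}_{-k,k})\bigr).$$

\step1 We show that Lemma \ref{arith} applies to $J_\chi$. Let $\zeta_1,\dots,\zeta_d$ be the eigenvalues of $\sigma$ on $W$. Put $e_l(s)=\lim\zeta_l^{sN}$ and $e_0=1$. Suppose that $e_l(s_0)=\sum_{i\ge1}c_ie_l(s_i)$ for all $l$. Then $\sum c_i=1$. Also $\sigma$ is semisimple, and each $\zeta_l^{s_iN}$ takes only finitely many values. So $\sigma^{s_0N}=\sum c_i\sigma^{s_iN}$ on $W$, for a set of $n$ in the ultrafilter. For these $n$, the cocycle $y=\sum c_iy_{s_iN}-y_{s_0N}$ is a function on $\Gamma$.

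Let $g$ have law $\nu^{(n)}_{-k,k}$, and put $g_i=S_{y_{s_iN}}(g)$. The $g_i$ have a common image in $\bar H$, and
$$\prod_{i\ge1}(g_ig_0^{-1})^{c_i}=\exp y(g)$$
is a function of their common component. Both properties persist for the limit of the joint laws. Take two copies $(g_i)$ and $(g_i')$ of the limit that have the same image in $\bar H$ and are conditionally independent given it. The elements $t_i=g_i'g_i^{-1}$ of $T$ satisfy $t_0=\prod_{i\ge1}t_i^{c_i}$. Minkowski's inequality now gives $J_\chi(s_0)\le\sum|c_i|J_\chi(s_i)$.

The characters $\chi$ for which $J_\chi(s)=0$ for all $s$ form an $F$-invariant group. Let $T_1\subset T$ be its annihilator, which is normal in $H_1$. If $\chi$ is non-trivial on $T_1$, then by Lemma \ref{arith} the sum of $J_\chi(s)^2$ over every open arc is infinite.

\step2 We show that $\nu=\nu_{a,b}$ is $T_1$-invariant on both sides whenever $\tau(a)<\tau(b)$. By symmetry it is enough to treat the left side. Let $\chi$ be non-trivial on $T_1$. Let $\mathcal H$ be the space of $\varphi\in L^2(H)$, for right Haar measure, with $\varphi(tg)=\chi(t)\varphi(g)$ for $t\in T$. Each probability measure $\beta$ acts on $\mathcal H$ by the contraction $R_\beta\varphi(u)=\int\varphi(ug)\,d\beta(g)$.

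Let $\beta=\nu_{sN-k,sN+k}$. It is carried by $H_1$. By Proposition \ref{limit}(1), $\bar\beta$ is left invariant under a compact group $C'$ that maps onto $F$. Suppose that $\varphi\in\mathcal H$ vanishes off $H_1$. For $u\in H_1$, the Cauchy--Schwarz inequality gives
$$|R_\beta\varphi(u)|^2\le\int|\hat\beta_{\chi^u}|^2\,d\bar\beta\cdot\int|\varphi(ug)|^2\,d\beta(g).$$
The second factor is a right $C'$-invariant function of $\bar u$, and its integral is $\|\varphi\|^2$. Averaging the first factor over $C'$, we get
\begin{equation}\label{contr}
\|R_\beta\varphi\|^2\le(1-J_\chi(s)^2/2)\,\|\varphi\|^2.
\end{equation}

Let $0<\delta<\tau(b-a)$, and take rationals $s_1<\dots<s_r$ in $(\tau(a),\tau(a)+\delta)$. Write
$$\nu=\eta_0\beta_1\eta_1\cdots\beta_r\eta_r,$$
where $\beta_i=\nu_{s_iN-k,s_iN+k}$ and the $\eta_i$ correspond to the gaps. By Lemma \ref{comp}, restricting $\eta_0,\dots,\eta_{r-1}$ to $H_1$ changes the product by at most $c\delta$ in norm. So (\ref{contr}) gives, for all $\varphi\in\mathcal H$,
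$$\|1_{H_1}R_\nu\varphi\|\le\Bigl(c\delta+\prod_i(1-J_\chi(s_i)^2/2)^{1/2}\Bigr)\|\varphi\|.$$
By Step 1 the product can be made arbitrarily small, and $\delta$ is arbitrary. So $R_\nu\varphi$ vanishes on $H_1$. In particular $\int\varphi\,d\nu=0$ for every continuous $\varphi\in\mathcal H$ with compact support. This holds for every $\chi$ that is non-trivial on $T_1$, which proves the invariance.

\step3 For $\chi$ trivial on $T_1$ we have $J_\chi(0)=0$. So, modulo $T_1$, the measure
$$\nu_{-k,k}=\nu_{-k,0}\,\nu_{0,j}\,\nu_{j,k}$$
is carried by the range of a Borel section of $H_1/T_1\to\bar H_1$. By Fubini's theorem, each factor of such a measure has the same property. This applies to $\nu_{0,k}$ and to $\nu_{-k,j}$.

For $\nu_{0,j}$-almost every $g$, the measure $g\nu_{j,k}$ is carried, modulo $T_1$, by the same section as $\nu_{0,k}$. These two measures also have the same image on $\bar H$, because $\theta_j$ is carried by one coset of $C$ and $\theta_{k-j}=\omega_C$. So they agree modulo $T_1$. Similarly $\nu_{-k,0}g'$ and $\nu_{-k,j}$ agree modulo $T_1$ for almost every $g'$. By Step 2,
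$$\nu_{0,N}=\nu_{0,k}\nu_{k,N}=g\,\nu_{j,N},\qquad\nu_{j-N,j}=\nu_{j-N,-k}\nu_{-k,j}=\nu_{j-N,0}\,g'.$$
By (\ref{twist}) we have $\nu_{0,N}=\mu h_\infty^{-1}$, $\nu_{j-N,0}=h_\infty^{-1}\nu_{j,N}h_\infty$ and $\nu_{j-N,j}=h_\infty^{-1}\lim\sigma^j(\mu)$. The lemma follows.
\end{proof}

We next show that large shears do spread the measure. The group $B$ maps onto the torus $K$, and one-parameter subgroups lift. So we can choose $(\alpha_t,t)$ in $B$ whose image $(\kappa_t)$ is dense in $K$. Write $\bar\mu=\gamma_1z$ on $\bar H\rtimes_\alpha\R$, as in Proposition \ref{limit}(2). In the next lemma, limits are ordinary limits.

\begin{lemma}\label{RL}
Let $W_1\subset W$ be a $K$-invariant subspace without non-zero fixed vectors. There is a linear map $v\mapsto\xi_v$ from $W_1$ to $\cW$, with $\dot\xi_v=v$, that has the following property. Let $y_n\in\cW$ and $r_n\to\infty$, and suppose that $\dot y_n/r_n$ converges to a vector whose $K$-orbit spans $W_1$. Then for every $\chi$, the functions $e^{i\chi(y_n)}$ tend to $0$ weakly in $L^2(E_\chi,\bar\mu)$, where
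$$E_\chi=\{g\in\bar H:\chi(\xi_v(g))\ne0\hbox{ for some }v\in W_1\}.$$
\end{lemma}

\begin{proof}
\noindent{\bf Step 1:} Composition with $\alpha_s$ preserves $\cW$ and fixes the cocycles that are functions on $\Gamma$. For small $s>0$, the operator $\kappa_s-1$ is invertible on $W_1$. So the cocycles $w\circ\alpha_s-w$, with $w\in\cW$ and $\dot w\in W_1$, form an $\alpha$-invariant space that maps isomorphically onto $W_1$. Extend this lift of $W_1$ to a linear lift of $W$. We regard the lift as a map $\Xi:\bar H\to U=\Hom(W,\ft)$, and put $\Xi_1(g)=\Xi(g)|_{W_1}$. Then $\Xi_1(\alpha_tg)=\Xi_1(g)\kappa_t$ for all $g$, and $\Xi(\alpha_tg)=\Xi(g)\kappa_t$ for $g\in\bar H^0$.

Kill the semigroup $\gamma$ on leaving the open subgroup $\bar H_1\rtimes\R$. That is, take the decreasing limit, over partitions of $[0,t]$, of the products of the restricted measures. The result is a semigroup of $C$-bi-invariant measures dominated by $\gamma_t$, of mass at least $1-ct$ by Lemma \ref{comp}. Since $\bar H_1=C\bar H^0$, its normalisation is $\eta_t\omega_C=\omega_C\eta_t$, where $(\eta_t)$ is a continuous convolution semigroup on $\bar H^0\rtimes\R$.

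The measure $\beta_t=\gamma_{1-t}z$ is $C$-bi-invariant, and $\bar\mu=\gamma_t\beta_t=\beta_t\gamma_t$. So $\eta_t\beta_t$ and $\beta_t\eta_t$ are within $O(t)$ of $\bar\mu$ in norm. Choose independent random elements $a\in\bar H^0$ and $b\in\bar H$ such that $a\cdot(\alpha_t,t)$ has law $\eta_t$ and $(\alpha_t,t)^{-1}b$ has law $\beta_t$. Then, up to errors $O(t)$ in norm,
\begin{equation}\label{cyc}
ab\hbox{ has law }\bar\mu,\qquad ba\hbox{ has law }\alpha_t(\bar\mu).
\end{equation}
Pushing $\eta_t$ forward to $U\rtimes\R$ shows that $\Xi(a)$ has the law of $\int_0^t dY_s\,\kappa_s$, for a L\'evy process $Y$ in $U$ that does not depend on $t$.

\step2 Call a real linear form $\chi$ on $\ft$ {\it tame} if the process $\chi\circ Y|_{W_1}$ is a compound Poisson process plus a linear drift. The tame forms make up a vector space, and the drift is linear in $\chi$. The generator of $\kappa_t$ is invertible on $W_1$. So there is $q\in\Hom(W_1,\ft)$ such that, for each tame $\chi$,
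$$\chi\circ\Xi_1(a)=\chi\circ(q\kappa_t-q)\quad\hbox{with probability }1-O(t).$$
Define $\xi(g)=\Xi_1(g)-(\Ad(g)q-q)$ and $\xi_v(g)=\xi(g)v$.

Fix $\chi$ and a component $D$ of $\bar H$, and put $\chi'=\chi^g$ for $g\in D$. We claim that the image of $\bar\mu|_D$ under $\chi\circ\xi$, a measure on $W_1^*$, has no atom except possibly at $0$. For $b\in D$ we have
\begin{equation}\label{add}
\chi\circ\xi(ab)=\chi\circ\xi(b)+\chi\circ\Xi_1(a),\qquad\chi\circ\xi(ba)=\chi\circ\xi(b)+\chi'\circ\Xi_1(a).
\end{equation}

Suppose that $\chi$ or $\chi'$ is not tame. Then one of the two last terms in (\ref{add}) is infinitely divisible, with a non-zero Gaussian part or an infinite L\'evy measure. So it has no atoms (\cite{Sa}, Theorem 27.4). By (\ref{cyc}), each atom of our measure has mass $O(t)$ for all $t$, so there are none.

Suppose that both are tame. For $g\in D$ we have
$$\chi\circ\xi(\alpha_tg)=\chi\circ\xi(g)\kappa_t+(\chi'-\chi)\circ(q\kappa_t-q).$$
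Together with (\ref{cyc}) and (\ref{add}), this shows that $\kappa_t$ moves our measure by $O(t)$ in norm. So each atom is fixed by $K$, and hence is $0$. This proves the claim.

\step3 Let $\mathcal P$ be the finite-dimensional space spanned by the constants and the real matrix coefficients of $\kappa_s$, with the supremum norm on $\R$. If $P_n\in\mathcal P$, $R_n\to\infty$ and $P_n/R_n$ tends to a non-constant function, then integration by parts, away from the critical points of the limit, gives
\begin{equation}\label{vdc}
\int_Ie^{iP_n(s)}\,ds\to0
\end{equation}
for every bounded interval $I$. Moreover, for each such $I$ of positive length there is a constant $A_I$ such that, for all $P\in\mathcal P$,
\begin{equation}\label{sup}
\sup P^2\le A_I\int_IP^2,\qquad\sup(1-\cos P)\le A_I\int_I(1-\cos P).
\end{equation}
The first inequality is equivalence of norms. For the second, normalise so that $|P(0)|\le\pi$. It then follows from the first inequality when $P$ is small, from (\ref{vdc}) when $P$ is large, and from compactness and analyticity in between.

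Let $f=1_D\cdot\varphi\circ\Xi$ with $\varphi\in C_c(U)$, and suppose that $f$ vanishes off $E_\chi$. Put $e_n=e^{i\chi(y_n)}$ and
$$I_n(t)=\int f\cdot(e_n\circ\alpha_t)\,d\bar\mu.$$
On $D$, the function $e_n$ depends only on $\Xi$, and $E_\chi$ is the inverse image of an open subset of $U$. So it is enough to prove that $I_n(0)\to0$. For this we may pass to subsequences.

Write $o(1)$ for quantities that tend to $0$ with $t$, uniformly in $n$. As $t\to0$, $\Xi(a)\to0$ in probability and $f\circ\alpha_t\to f$ pointwise. So (\ref{cyc}) gives
\begin{align}
I_n(0)&=\E[(fe_n)(b)]\ \E e^{i\chi(y_n(a))}+o(1),\label{i1}\\
I_n(t)&=\E[(fe_n)(b)]\ \E e^{i\chi'(y_n(a))}+o(1),\label{i2}\\
I_n(0)&=\E[(fe_n)(\alpha_{-t}b)]\ \E e^{i\chi'(y_n(\alpha_{-t}a))}+o(1).\label{i3}
\end{align}
By the L\'evy--Khintchine formula,
$$|\E e^{i\chi(y_n(a))}|=\exp\Bigl(-\int_0^t\psi_\chi(\kappa_s\dot y_n)\,ds\Bigr).$$
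Here $\psi_\chi(v)$ is a non-negative quadratic form plus an integral of functions $1-\cos\ell(v)$, $\ell\in W^*$. The corresponding factors in (\ref{i2}) and (\ref{i3}) have moduli of the same form, with $\psi_{\chi'}$ integrated over $[0,t]$ and $[-t,0]$ respectively.

Suppose that $\sup_s\psi_\chi(\kappa_s\dot y_n)$ or $\sup_s\psi_{\chi'}(\kappa_s\dot y_n)$ tends to infinity. By (\ref{sup}), for fixed $t$ the second factor in (\ref{i1}) or in (\ref{i3}) tends to $0$. Hence $I_n(0)\to0$.

Otherwise we may assume that both suprema are bounded. Then (\ref{i1}) and (\ref{i2}) give $|I_n(t)|=|I_n(0)|+o(1)$. So it is enough to show that $\int_0^\delta|I_n(t)|^2dt\to0$ for each $\delta>0$. This integral equals
$$\iint f(g)\overline{f(g')}\int_0^\delta\exp\Bigl(i\chi\bigl((\Xi(g)-\Xi(g'))\kappa_t\dot y_n\bigr)\Bigr)dt\ d\bar\mu(g)\,d\bar\mu(g').$$
By Step 2, the form $\chi\circ(\Xi(g)-\Xi(g'))$ is non-zero on $W_1$ for almost all pairs with $f(g)f(g')\ne0$. For such a pair, the phase divided by $r_n$ tends to a non-zero matrix coefficient of $W_1$. This is non-constant, since $W_1$ has no fixed vectors. We conclude by (\ref{vdc}) and dominated convergence.
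\end{proof}

Comparing the last two lemmas gives the rigidity statement that we need.

\begin{proposition}\label{rigid}
Let $w_n\in\cW$ be correcting. After passing to a power and a subsequence, there are $\xi_n\in\cW$ with $S_{\xi_n}(\mu)=\mu$ such that $\dot w_n-\dot\xi_n$ is at bounded distance from the fixed space $W^{\sigma_n}$. In particular, $\xi_n$ is correcting.
\end{proposition}

\begin{proof}
Put $W_0=\{\dot\xi:\xi\in\cW,\ S_{t\xi}(\mu)=\mu\hbox{ for all }t\in\R\}$. Fix a Euclidean norm on $W$, and let $r_n$ be the distance from $\dot w_n$ to $W_0+W^{\sigma_n}$. We must rule out $r_n\to\infty$.

If $S_\xi(\mu)=\mu$, then $(S_\xi(\rho),S_\xi\sigma S_\xi^{-1},S_\xi(h),N)$ is a twisted root sequence of $\mu$. It is unchanged modulo $T$, and $w-\xi$ is correcting for it. We may also subtract from $w$ a cocycle whose restriction lies in $W^\sigma$. So we may assume that $\dot w_n$ is orthogonal to $W_0+W^{\sigma_n}$.

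The uniform measures on the finite groups $\langle\sigma_n|_W\rangle$ converge to the Haar measure of $K$. So their averaging projections converge to the averaging projection $\Pi$ of $K$. Hence the unit vector $u=\lim\dot w_n/r_n$ is orthogonal to $W_0+W^K$. Let $W_1$ be the span of the $K$-orbit of $v=u-\Pi u$, and apply Lemma \ref{RL} to it.

Put $y_k=w-w\circ\sigma^k$. For $t>0$, choose $k\in\Lambda$ with $\tau(k)=t$ and $\lim\sigma^k|_W=\kappa_t$. Then $\lim\dot y_k/r_n=(1-\kappa_t)v$. For $t$ near $0$, the orbit of this vector spans $W_1$. Lemma \ref{RL}, applied along a suitable subsequence, shows that $\theta=\lim S_{y_k}(\mu)$ satisfies
\begin{equation}\label{vanish}
\bar\theta=\bar\mu,\qquad\hat\theta_\chi=0\hbox{ on }E_\chi\hbox{ for every }\chi.
\end{equation}
These conditions are closed. Letting $t\to0$ and using (D), we obtain a small $j\ge0$ for which $\theta=\lim S_{y_j}(\mu)$ satisfies (\ref{vanish}).

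Since $\hat\theta_\chi$ is a weak limit of functions of modulus $|\hat\mu_\chi|$, we have $|\hat\theta_\chi|\le|\hat\mu_\chi|$ almost everywhere. On the other hand, (\ref{split}) and Lemma \ref{noloss} give $J_\chi(\theta)=J_\chi(\mu)$. By (\ref{J}), it follows that $|\hat\theta_\chi|=|\hat\mu_\chi|$. So $\hat\mu_\chi$ vanishes on $E_\chi$ for every $\chi$. This implies that $S_{t\xi_v}(\mu)=\mu$ for all $t$. Thus $u=v+\Pi u\in W_0+W^K$, a contradiction.
\end{proof}

\section{Lie groups}

\begin{lemma}\label{correct}
The twisted root sequence of Lemma \ref{normal} admits a correcting sequence of cocycles.
\end{lemma}

\begin{proof}
Let $\fh$ be the Lie algebra of $H$, and let $\pi:\fh\to\ft$ be a linear projection. Put $b_k=\pi\,d\sigma^k-\pi\in\Hom(\fh/\ft,\ft)$. Write $\sigma b=b\circ d\sigma$, so that $b_{j+k}=b_j+\sigma^jb_k$. By (R), $w$ is correcting as soon as $b_k-(1-\sigma^k)\dot w$ is bounded.

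The group $H$ acts on $\Hom(\fh,\ft)$ by $g\cdot b=\Ad(g)\,b\,\Ad(g)^{-1}$. Let $V$ be the space of its fixed vectors in $\Hom(\fh/\ft,\ft)$. Then $\sigma$ preserves $V$, and $\sigma^N=1$ on $V$. For each $g\in H$, the element
$$g\cdot b_k-b_k=\sigma^k\bigl(\sigma^k(g)\cdot\pi-\pi\bigr)-(g\cdot\pi-\pi)$$
is bounded. So $b_k$ is at bounded distance from $V$. Also $b_N=\pi\Ad(h)-\pi$ is bounded. By Lemma \ref{lin}, $b_k=(1-\sigma^k)b+O(1)$ for some $b\in V$. Subtracting its $\sigma$-average, we may take $b$ in $(\sigma-1)V=(\sigma-1)^2V$. Write $b=(\sigma-1)^2b'$ with $b'\in V$. It remains to extend $b$ to a cocycle on $H$.

The map $b'$ vanishes on $[\fh,\fh]$, so it integrates to a homomorphism on the universal cover of $H^0$. Since $\sigma$ is trivial on $\pi_1(H^0)$ modulo torsion, $(\sigma-1)b'$ integrates to an $H$-equivariant homomorphism $\psi:H^0\to\ft$.

Write $H$ as an increasing union of compactly generated open subgroups $H^{(i)}$. The spaces of cocycles on the $H^{(i)}$ are finite-dimensional, so they satisfy the Mittag-Leffler condition. Hence there is an $i$ such that every homomorphism $H^0\to\ft$ that extends to a cocycle on $H^{(i)}$ also extends to one on $H$. For large $n$, $\sigma$ fixes every component of $H^{(i)}$. Then $g\mapsto\psi(\sigma(g)g^{-1})$ is a cocycle on $H^{(i)}$, and its restriction to $H^0$ is $b$.
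\end{proof}

\begin{theorem}\label{main}
Let $\mu$ be an infinitely divisible measure on an arbitrary Lie group, and let $H=G(\mu)$. Then there are a continuous one-parameter group $\alpha$ of automorphisms of $H$, a continuous convolution semigroup $(\gamma_t)$ on $H\rtimes_\alpha\R$ with $\gamma_t$ carried by $H\times\{t\}$, and an element $z\in H\rtimes_\alpha\R$ commuting with every $\gamma_t$, such that
$$\mu=\gamma_1z.$$
If $H$ is compactly generated, then $z$ can be taken central. In that case $\mu$ itself is embeddable in a Lie group that contains $H$ as a closed normal subgroup with quotient a circle.
\end{theorem}

\begin{proof}
Take the twisted root sequence of Lemma \ref{normal}, and let $\cW$ be the space of all cocycles. By Lemma \ref{correct} and Proposition \ref{rigid}, there is a correcting sequence $\xi$ with $S_\xi(\mu)=\mu$. Then
$$(S_\xi(\rho),\ S_\xi\sigma S_\xi^{-1},\ S_\xi(h),\ N)$$
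is a twisted root sequence of $\mu$ to which Proposition \ref{limit} applies. This proves the first assertion.

If $H$ is compactly generated, then $\Aut(H)$ is a Lie group \cite{Ho2}, and Proposition \ref{limit}(3) applies. The required group is $(H\rtimes_\alpha\R)/\langle z\rangle$.
\end{proof}

We now decide when the semigroup can be found in $G$ itself. Step 1 below follows the approach of \cite{DM3}.

\begin{theorem}\label{crit}
A probability measure $\mu$ on a Lie group $G$ is embeddable in $G$ if and only if it has roots of all orders whose images on $G/G^0$ form a tight family.
\end{theorem}

\begin{proof}
The condition is necessary, as the roots $\gamma_{1/N}$ show. Assume that it holds. Apply Theorem \ref{shift} to the given roots of order $n!$. We may assume that the elements $x$ lie in one component of $G$. This component has finite order, because $x^N$ is bounded. Passing to a power, we get $x\in G^0$. This is the only use that we make of the hypothesis. We also pass to the power given by Lemma \ref{normal}.

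Let $\fg$ be the Lie algebra of $G$. Let $Z$ be the centre of $G^0$, with Lie algebra $\fc$, and now put $T=T(G)$. We shall use the following fact for sequences $y\in G^0$ and a closed subgroup $Z'$ of $Z$.

\begin{enumerate}
\item[$(*)$] If $y^k$ is bounded modulo $Z$ and $y^N$ is bounded modulo $Z'$, then $y^k$ is bounded modulo $Z'$.
\end{enumerate}

\noindent Indeed, write $y^k$ as a bounded element times $a_k\in Z$. The compactly generated abelian group $Z/Z'$ has a proper homomorphism to a vector space, and Lemma \ref{lin} applies there with $\sigma=1$.

For $X\in\fg$ and $g\in H=G(\mu)$, put $\partial X(g)=X-\Ad(g)X$. Let $\fz$ be the Lie algebra of those $X$ for which $\partial X$ takes values in $\fc$. For $X\in\fz$, conjugation by $\exp X$ acts on $H$ by $g\mapsto\exp(\partial X(g))g$. Under products of such elements, the $\fc$-valued cocycles $\partial X$ add. Call a sequence $v=v_n$ in $\partial\fz$ {\it good} if there are $u=u_n\in G^0$ such that
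$$ugu^{-1}=\exp(v(g))\,g\quad(g\in H),\qquad ux^ku^{-1}\hbox{ is bounded modulo }Z^0.$$
Given the first condition, $(*)$ shows that boundedness modulo $Z$ is enough.

\step1 We construct a good sequence. Let $\tilde H$ be the Zariski closure of $\Ad(H)$, and let $P$ be its normaliser in $\Aut(\fg)$. By Chevalley's theorem, $L=\Ad([G^0,G^0])$ is almost algebraic. Let $Q$ be the identity component of the centraliser of $\tilde H$ in $L$. It is normal in $P$, and its Lie algebra lies in ${\rm ad}\,\fz$. Put $y=\Ad(x)\in P$.

Since $x^N$ is bounded, $x^k$ is bounded in the largest vector quotient of $G^0$. So $x^k\in E\,[G^0,G^0]$ for a compact set $E$, and $y^k$ is bounded modulo $L$. Conjugation by $y^{\pm k}$ is bounded on the linear span of $\Ad(H)$, so $y^k$ is also bounded modulo the centraliser of $\tilde H$. Hence $y^k$ is bounded modulo $Q$.

The image of $\langle y\rangle$ in $P/\tilde H$ is finite. Its images in $P/\tilde HQ$ lie in one compact set, so we may assume that they converge to a compact subgroup $D$. By the theorem of Montgomery and Zippin \cite{MZ}, bounded elements conjugate them into $D$. The inverse image of $D$ in $P/\tilde H$ has finitely many components, and it is the product of the image of $Q$ and a maximal compact subgroup. So each of its compact subgroups is conjugate into that maximal one by an element of $Q$. Since $Q$ is normal, it follows that after conjugating $y$ by an element of $Q$, the powers $y^k$ are bounded modulo $\tilde H$. They are then bounded modulo $A=\tilde H\cap Q$.

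The group $A$ is abelian and has finitely many components. Write $y^k=a_kb_k$, with $a_k\in A$ and $b_k$ bounded. Then $y^k$ acts boundedly on $A$, and $a_N$ is bounded. Lemma \ref{lin}, applied modulo the maximal compact subgroup of $A$, gives $a\in A$ such that $a^{-1}y^ka$ is bounded.

Lifting the conjugating elements, we find $u$ in the analytic subgroup of $\fz$ such that $\Ad(ux^ku^{-1})$ is bounded. Now $ux^ku^{-1}\in E\,[G^0,G^0]$, and $L$ is closed. So $ux^ku^{-1}$ is bounded modulo $Z$, and $u$ gives a good sequence.

\step2 The automorphism $\sigma$ acts on $V=\partial\fz/\partial\fc$ by composition, and $\sigma^N=1$ there. Let $v$ be good, with corresponding $u$. Adding a bounded sequence to $v$ clearly preserves goodness. So does adding any $\partial X$ whose class in $V$ is $\sigma$-fixed. To see this, put $x'=uxu^{-1}$. The operator $\Ad(x')$ preserves $\fz$ and induces $\sigma^{-1}$ on $V$, and $\Ad(x')^N$ is trivial on $\fz/\fc$. Average $X$ over the first $N$ powers of $\Ad(x')$, and adjust the result by an element of $\fc$. This leaves $\partial X$ unchanged and gives $\Ad(x')X-X\in\fc$. Then $\exp X$ commutes with $x'$ modulo $Z^0$, and we replace $u$ by $\exp(X)u$.

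Let $\cW$ be the space of $\ft$-valued elements of $\partial\fz$. We claim that $\cW$ contains a good sequence. Write $x'^k=\exp(Y_k)b_k$, with $Y_k\in\fc$ and $b_k$ bounded. For $g\in H$, computing $u\sigma^k(g)u^{-1}$ in two ways gives
$$\exp(v(\sigma^kg))\,\sigma^k(g)=\exp\bigl(v(g)+\partial Y_k(g)\bigr)\,b_kgb_k^{-1}.$$
So $v\circ\sigma^k-v-\partial Y_k$ is bounded modulo $\ft$ at each $g$. Hence $v\circ\sigma^k-v$ is bounded modulo $\cW+\partial\fc$. Averaging over $k$, we see that $v$ is the sum of a bounded term, a term with $\sigma$-fixed class, and an element $w$ of $\cW$. Then $w$ is good.

\step3 We apply Section 5 to the group $HT$, the torus $T$ and the space $\cW$. Let $u$ correspond to $w$. The automorphism $S_w\sigma^kS_w^{-1}$ of $HT$ is conjugation by $ux^ku^{-1}$. So it and its inverse have bounded derivatives. They are also pointwise bounded, since they agree with $\sigma^{\pm k}$ modulo $T$. Thus (R) holds and $w$ is correcting.

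Proposition \ref{rigid} gives $\xi=\partial X\in\cW$ such that $\exp X$ commutes with $\mu$. Conjugate $\lambda$ and $x$ by $\exp X$. For the new root sequence, $w-\xi$ is good. It is the sum of a bounded term and a term $w'\in\cW$ whose restriction $\dot w'$ is $\sigma$-fixed.

The cocycle $w'\circ\sigma-w'$ is constant on the components of $HT$. The elements of the finite-dimensional space $\cW$ with this property are determined by their values on finitely many components. So they are fixed by $\sigma_n$ for large $n$. Hence $(\sigma-1)^2w'=0$. Since $\sigma$ has finite order on $V$, the class of $w'$ is $\sigma$-fixed. By Step 2, the zero sequence is good.

So there is $u$ centralising $H$ such that $ux^ku^{-1}$ is bounded modulo $Z^0$. As $ux^Nu^{-1}=x^N$, it is bounded by $(*)$. Therefore $\lambda'=u\lambda u^{-1}$ is a root sequence of $\mu$ for which $\lambda'^k=(\lambda^kx^{-k})(ux^ku^{-1})$ is bounded. Apply Proposition \ref{limit}(3) to the twisted root sequence $(\lambda',{\rm id},e,N)$ on $HG^0$, for which $B=\R$. Projecting from $HG^0\times\R$ to $HG^0$ embeds $\mu$.
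\end{proof}

\begin{corollary}\label{cor}
Let $G$ be a Lie group. Suppose that the torsion of $G/G^0$ has bounded order, and that no non-trivial element of $G/G^0$ has roots of all orders. Then $G$ has the embedding property.
\end{corollary}

\begin{proof}
In Theorem \ref{shift} we may assume that the elements $x^N$ lie in one component of $G$. This component has roots of all orders, so it is $G^0$. A fixed power of $x$ then lies in $G^0$, and the preceding proof applies.
\end{proof}

The hypothesis holds, for instance, if $G/G^0$ is finite, or hyperbolic, or a finitely generated linear group in characteristic zero.

\section{Examples}

\begin{example}
We show that $\alpha$ cannot always be taken trivial in Theorem \ref{main}, and that the bound on torsion is needed in Corollary \ref{cor}.

Let $H=\C\rtimes\{\pm1\}$, let $\alpha_t$ be rotation of $\C$ by $2\pi t$, and let $r=(1,-1)$. Let $\nu_t$ be the law of $\alpha_{s_1}(r)\cdots\alpha_{s_j}(r)$, where $s_1<\dots<s_j$ are the points in $[0,t]$ of a Poisson process of small intensity $\varepsilon$. Let $G=H\rtimes\bigoplus_n\Z/n\Z$, where a generator $u_n$ of $\Z/n\Z$ acts as $\alpha_{1/n}$. The group $G/G^0$ is residually finite. The measure $\mu=\nu_1$ has the $n$-th root $\nu_{1/n}u_n$.

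Suppose that $\mu=\gamma_1z$, where $(\gamma_t)$ is a continuous convolution semigroup on $G$ commuting with $z\in G$. The image of $\gamma_1$ on $G/G^0$ is a Poisson measure, which forces $\gamma_t\in P(H)$ and $z\in\C$. Conjugation by $z$ preserves $\mu$ and translates the other component of $H$ by $2z$. So $z=e$.

For $t\le1$, the measure $\gamma_t$ then has an atom $g_t$ of mass at least $e^{-\varepsilon}$, and $g_sg_t=g_{s+t}$. Since $g_t\in\C$ and $g_1=e$, we have $g_t=e$ for rational $t$. Square roots near the identity of a Banach algebra are unique, so
$$\log\mu=\lim_j2^j(\gamma_{2^{-j}}-\delta_e).$$
This measure is non-negative away from $e$.

On the other hand, the restriction of $\log\mu$ to $\C\setminus\{0\}$ is $\frac14\varepsilon^2(\beta-\check\beta)+O(\varepsilon^3)$ in norm. Here $\beta$ is the law of $e^{2\pi is_1}-e^{2\pi is_2}$, for $(s_1,s_2)$ uniform on $0<s_1<s_2<1$. The mean of $\beta$ is not zero. So $\beta-\check\beta$ is a non-zero signed measure of total mass zero, and we have a contradiction for small $\varepsilon$.
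\end{example}

\begin{example}
Theorem \ref{main} does not extend to all locally compact groups, even to those with SCP.

Let $H=(\Z/3\Z)^{\Q/\Z}$ with the product topology. Let $G=H\rtimes\Q/\Z$, where the discrete group $\Q/\Z$ shifts the coordinates. Every element of $G$ has finite order. So $G$ is point-wise distal, and it has SCP by \cite{RS}.

Let $\beta$ be the uniform measure on $\{0,1\}\subset\Z/3\Z$, and let $\mu$ be the product of copies of $\beta$ over all coordinates. Then $G(\mu)=H$. Let $\rho_N$ be the product measure that is $\beta$ on the coordinates in $[0,1/N)$ and $\delta_0$ on the others. Then $\rho_N$, multiplied by the shift by $1/N$, is an $N$-th root of $\mu$.

Continuous one-parameter groups of automorphisms of $H$ are trivial. So the conclusion of Theorem \ref{main} would make a translate of $\beta$ a Poisson measure on $\Z/3\Z$. This is impossible, since the support of such a measure is a subgroup. For the same reason, no translate of $\mu$ is embeddable in $G$.
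\end{example}

\end{document}
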